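# An Almost Single-Exponential Algorithm for Pathwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, for an $n$-vertex graph $G$ and an integer $k$, runs in time $2^{O(k\log^3k)}n^{O(1)}$ and finds a path decomposition of $G$ of width at most $k$ whenever there is one. The best published dependence on $k$ that we know of is $2^{O(k^2)}$, obtained with the typical sequences introduced in 1991. Under the Satisfiability Hypothesis, our exponent $k^{1+o(1)}$ cannot be lowered to $k^{1-\varepsilon}$.

## 1 Introduction

A *path decomposition* of a graph $G$ is a sequence of vertex sets, called *bags*, such that the ends of every edge share a bag and every vertex occurs in a non-empty interval of bags. Its *width* is the largest bag size minus one. The *pathwidth* of $G$ is the least width of a path decomposition. Robertson and Seymour introduced it in the first Graph Minors paper [RS83], and it is one less than the node search number [KP85].

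Computing pathwidth is NP-hard [ACP87], so one asks for the best $f$ in a running time $f(k)n^{O(1)}$. In 1991, Bodlaender and Kloks [BK96] and Lagergren and Arnborg [LA91] introduced dynamic programming with typical sequences. It gives $f(k)=2^{O(k^3)}$ for treewidth and $f(k)=2^{O(k^2)}$ for pathwidth. Bodlaender [Bod96] and Fürer [Für16] made the dependence on $n$ linear.

Korhonen and Lokshtanov [KL22] brought treewidth down to $2^{O(k^2)}$. Their method may disregard a component that hangs off a bag. In a path decomposition such a component must be placed somewhere along the path, where it competes with everything else. Indeed, computing pathwidth is W[1]-hard parameterized by treewidth [J+26]. We show that the exponent for pathwidth is nevertheless almost linear.

**Theorem 1.1.** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k\ge2$, in time $2^{O(k\log^3k)}n^{O(1)}$ returns a path decomposition of $G$ of width at most $k$ or reports that none exists.*

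Bonnet's linear-size reduction from 3-SAT to treewidth [Bon25] produces co-bipartite graphs, on which pathwidth equals treewidth. Hence a $2^{O(k^{1-\varepsilon})}n^{O(1)}$ time algorithm would refute the Satisfiability Hypothesis of Stearns and Hunt [SH90]; see [MIT26]. In this sense Theorem 1.1 determines the power of $k$ in the exponent. The algorithm uses exponential space, and we have not optimized the polynomial.

| Reference | $f(k)$ | Dependence on $n$ |
|---|---|---|
| Bodlaender and Kloks [BK96] | $2^{O(k^2)}$ | $n^{O(1)}$ |
| Bodlaender [Bod96] | $2^{O(k^3)}$ | $n$ |
| Fürer [Für16] | $2^{O(k^2)}$ | $n$ |
| This paper | $2^{O(k\log^3k)}$ | $n^{O(1)}$ |

**Methods.** We decide reachability in the node search game, using that recontamination does not help [LaP93, BS91]. Several ingredients are borrowed.

- Uncrossing with minimum separators goes back to [Tho90, BD02]. It is the pulling lemma of [KL22], which also exploits strictly linked pairs and important separators.
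- Performing a harmless move early resembles Tamaki's commitments [Tam11].
- Lemma 4.4 is a variant of the anti-isolation lemma (see [PW18]), proved by a doubling argument in the style of region growing [LR99].

The main new steps are a quasipolynomial bound for anti-isolation under a linkedness assumption (Lemma 4.4), a normal form for positions (Lemma 4.5), and a short description of where a nested part of an optimal search takes place (Lemma 7.1).

**Organization.** Section 2 is an overview, and Sections 3 and 4 contain preliminaries and tools. Section 5 reduces Theorem 1.1 to a problem that we call Linked Search. Sections 6–8 analyze its solutions, and Section 9 gives the algorithm. We conclude in Section 10.

## 2 Overview

Consider a search with $h$ cops. A *$\sigma$-gap* is a stretch that begins and ends with $\sigma$ idle cops and has fewer idle cops in between. Gaps are nested to depth at most $h$. We build tables for $s=0,1,2,\dots$, where the tables of scale $s$ certify all $(s+1)$-gaps of a suitable search. Each table belongs to a *region* of the graph that contains the gap. We need both the tables and their number to be small.

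**Small tables.** We fix an elimination forest of logarithmic depth and precompute an optimal way to sweep each subtree along disjoint paths. An $(s+1)$-gap meets few subtrees whose sweep needs more than $s$ additional cops. Its region is therefore covered by a few known sweeps. With $s$ idle cops, these sweeps bring any position to one of $2^{k\,\mathrm{polylog}}$ normal forms.

**Few regions.** A gap may act in $k$ distant places that are tied together only by vertices of high degree. Guessing these places would cost $n^k$. We choose a search in which contaminated parts are not left behind without a reason, and find the places by descending the forest while following the enclosing gaps. By anti-isolation, each jump down the forest has quasipolynomially many destinations. A charging argument shows that $O(k\log k)$ jumps suffice.

## 3 Preliminaries

We write $N(X)$ and $N[X]$ for the open and closed neighborhoods of a vertex set $X$.

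### 3.1 States and chains

A *state* of a graph $J$ is a function $x:V(J)\to\{0,1,2\}$ with no edge between the values $0$ (contaminated) and $2$ (clear). The vertices of value $1$ are its *cops*, and their number $|x|$ is its *level*. States are ordered pointwise. Pointwise minima and maxima are states, and
$$|x\wedge y|+|x\vee y|=|x|+|y|.\tag{1}$$

A *walk* is a sequence of states in which each move changes one value by one. Its *peak* is its largest level. A *chain* is an increasing walk. Each of its *steps* is the *birth* ($0\to1$) or the *death* ($1\to2$) of a vertex. When we transform a walk, we silently drop repeated states.

Let $\operatorname{sn}(J)$ be the least peak of a chain from $0$ to $2$. The cop sets of such a chain form a path decomposition, and every path decomposition gives a chain. Thus the pathwidth is $\operatorname{sn}(J)-1$. For a vertex set $D$ we write $\operatorname{sn}(D)=\operatorname{sn}(G[D])$.

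**Lemma 3.1.** *If $a\le b$ and some walk from $a$ to $b$ inside $[a,b]$ has peak at most $h$, then so does some chain.*

*Proof.* This is the argument of [BS91]. View a state as the set of steps it has performed. Consider sequences $a=x_0,\dots,x_m=b$ in $[a,b]$, with levels at most $h$, in which each $x_i$ has at most one step that $x_{i-1}$ lacks. Choose one that minimizes $\sum(|x_i|+1)$, and then the total size of the step sets.

Replacing $x_i$ by $x_{i-1}\vee x_i$, or $x_{i-1}$ by $x_{i-1}\wedge x_i$, preserves the condition on steps. Hence $|x_{i-1}\vee x_i|\ge|x_i|$. By (1), $|x_{i-1}\wedge x_i|\le|x_{i-1}|$, and therefore $x_{i-1}\le x_i$. ∎

### 3.2 Linked pairs

For $a\le b$, the *support* of $(a,b)$ is $\{v:a(v)<b(v)\}$, and its *interior* is $\{v:a(v)=0,\ b(v)=2\}$. The pair is *linked* if $|a|=|b|\le|z|$ for all $z\in[a,b]$. The *height* of a chain from $a$ to $b$ is its peak minus $|a|$, and the height of the pair is the least height of a chain. A linked pair with $a\neq b$ is *prime* if all states strictly between $a$ and $b$ have larger level.

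**Lemma 3.2.** *Suppose $a\le b$ and $|a|\le|z|$ for all $z\in[a,b]$. Then there are $|a|$ disjoint paths from the cops of $a$ to cops of $b$. All their vertices except the first have value $0$ in $a$.*

*Proof.* Let $S$ separate the two cop sets. Let $z$ be $1$ on $S$, $2$ on the components of $J-S$ containing cops of $a$, and $0$ elsewhere. All cops of $(z\vee a)\wedge b$ lie in $S$, so $|S|\ge|a|$ and Menger's theorem applies. Each path contains only one cop of $a$ and ends at a vertex with $a\le1$, which gives the last claim. ∎

The same correspondence lets us minimize the level over an interval in polynomial time. We call the birth of $u$ and the death of $v$ *dependent* if $u=v$ or $uv$ is an edge.

**Lemma 3.3.** *Let $(a,b)$ be linked and given with a chain of height $s$.*

1. *A maximal increasing sequence of states of level $|a|$ in $[a,b]$ can be found in polynomial time. It splits $(a,b)$ into prime pairs, each with a chain of height at most $s$.*
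2. *If $(a,b)$ is prime, the second and penultimate states of the chain form a linked pair of level $|a|+1$, called the* inner pair. *Moreover, the steps are connected under dependency, so the support is connected.*

*Proof.* To find an intermediate state, minimize the level after trying all first and last steps. For consecutive states $c,c'$ of the sequence, the map $r\mapsto(r\vee c)\wedge c'$ does not increase levels in $[a,b]$, by (1).

The first claim of (2) is immediate. If the steps split into two independent sets, performing either set gives a state strictly between $a$ and $b$. These two levels sum to $2|a|$, contradicting primality. ∎

### 3.3 Linkages

A *linkage* is a set of disjoint directed paths, possibly with a single vertex. The *excess* $\operatorname{ex}(x)$ of a state is the number of cops off the paths plus the number of path arcs $uv$ with $x(u)\le1\le x(v)$. The term of an arc equals $[x(v)\ge1]-[x(u)=2]$. So every term is non-negative and satisfies (1), and
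$$|x|=\operatorname{ex}(x)+\#\{\text{first vertices with }x\ge1\}-\#\{\text{last vertices with }x=2\}.\tag{2}$$
The *width* of the linkage is the minimum, over chains from $0$ to $2$, of the largest excess.

**Lemma 3.4.** *Restricting a linkage to an induced subgraph does not increase its width. Moreover, let $a$ be $1$ on the first vertices and $0$ elsewhere, and let $b$ be $1$ on the last vertices and $2$ elsewhere. Then $(a,b)$ is linked, and its height equals the width.*

*Proof.* Restriction only deletes terms. States below $a$ or above $b$ have excess $0$, and in $[a,b]$ the level is the excess plus the number of paths. Finally, $r\mapsto(r\vee a)\wedge b$ does not increase the excess. ∎

By Lemma 3.2, every linked pair arises in this way once the vertices with $a=2$ or $b=0$ are deleted.

## 4 Toolbox

### 4.1 Separators and components

Given a vertex $r$ and a set $T$, a connected set $X\ni r$ is *important* if $N[X]\cap T=\emptyset$ and no connected $X'\supsetneq X$ with $N[X']\cap T=\emptyset$ has $|N(X')|\le|N(X)|$.

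**Lemma 4.1** ([Mar06, CLL09]). *There are at most $4^c$ important sets with $|N(X)|\le c$, and they can be listed in time $4^cn^{O(1)}$.*

**Lemma 4.2.** *Let $T\subseteq V(J)$ and $2,|T|,c\le K$. In time $K^{O(c)}n^{O(1)}$ one can list $K^{O(c)}$ sets and partitions such that, for every $S$ with $|S|\le c$:*

1. *some listed set $S_1$ satisfies $S\cap T\subseteq S_1\subseteq S$, and all but $2|S\setminus S_1|$ of the components of $J-S$ meeting $T$ are components of $J-S_1$;*
2. *the partition of $T\setminus S$ by the components of $J-S$ is listed.*

*Proof.* Start with $S_1=\emptyset$. In each component of $J-S_1$ take a minimal tree containing its vertices of $T$. At most $2K$ vertices of these trees lie in $T$ or have degree at least three. If $S$ contains one of them, guess it, add it to $S_1$, and repeat.

At the end, a component containing $j\ge1$ vertices of $S$ has its vertices of $T$ in at most $j+1\le2j$ pieces of its tree. This gives (1). For (2), guess which of the at most $2K$ subdivided edges of the trees meet $S$, and how the at most $2c$ resulting pieces are grouped. ∎

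**Lemma 4.3.** *Given a path decomposition of $G$ of width $O(k)$ and $c=O(k)$, one can list in time $k^{O(k)}n^{O(1)}$ a family $\mathcal D$ such that, whenever $|S|\le c$, all but $O(k\log k)$ components of $G-S$ belong to $\mathcal D$.*

*Proof.* Let the bags be $X_1,\dots,X_m$, with $X_1$ and $X_m$ empty. For all $i\le j\le l$, apply Lemma 4.2 to $J=G[X_i\cup\dots\cup X_l]$ and $T=X_i\cup X_j\cup X_l$. Put the components of every $J-S_1$ into $\mathcal D$.

Call a vertex *inner* for $(i,l)$ if it occurs only strictly between $i$ and $l$. Suppose $S$ has $z$ inner vertices, and consider the components of $G-S$ that consist of inner vertices. If $z=0$, all of them are in $\mathcal D$. Otherwise choose $j$ so that $S$ has at most $z/2$ inner vertices for each of $(i,j)$ and $(j,l)$. All but $2z$ of the components that meet $X_j$ are in $\mathcal D$, and the others are inner for $(i,j)$ or $(j,l)$. Induction gives $O(z\log(z+1))$ exceptions. ∎

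### 4.2 Linked anti-isolation

Without condition (c) below, a binary tree shows that $m$ can be exponential in $K$.

**Lemma 4.4.** *Let $K\ge2$, let $r$ be a vertex, and let $W$ be a vertex set with $|W|\le K$. Suppose the vertex sets $Z_1,\dots,Z_m$ and $H_1,\dots,H_m$ satisfy, for every $i$:*

- *(a) $r\in H_i$, $|N(H_i)|\le K$, and $N[H_i]$ meets at most $K$ of the sets $Z_j$;*
- *(b) some path from $r$ to $Z_i$ has all vertices but the last in $H_i$;*
- *(c) there are disjoint paths from all vertices of $N(H_i)\setminus(W\cup Z_i)$ to $W\cup Z_i$, with all vertices but the first in $H_i$.*

*Then $m\le2^{O(\log^2K)}$.*

*Proof.* For a uniformly random $i$, let $p(v)=\Pr[v\in H_i]$ and $q(v)=\Pr[v\in N[H_i]]$. Then $\sum_v(q(v)-p(v))\le K$. The intervals $[p(v),q(v)]$ of adjacent vertices intersect.

Put $\theta_0=10K^2/m$ and $\theta_1=1/(10K)$. We may assume $\theta_0<\theta_1$. Call $i$ *bad* if some vertex of $Z_i$ has $q>\theta_0$. By (a), at most a $1/(10K)$ fraction of the indices are bad.

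Call $v$ *narrow* if $q(v)\le(10K+1)p(v)$. The other vertices have total $p$-value at most $1/10$. Let $\kappa(\theta)$ be the total $p$-value of the narrow vertices whose interval contains $\theta$.

Let $\theta_0<\theta<\theta_1$. If $i$ is not bad, the path in (b) has a vertex of $H_i$ whose interval contains $\theta$. Hence $\kappa(\theta)\ge1/2$.

Next, for $\theta_0<\beta<\alpha<\theta_1$ we claim
$$\sum_{v:\ \beta<p(v),\ q(v)<\alpha}(q(v)-p(v))\le\kappa(\alpha)+\kappa(\beta)+1\le2(\kappa(\alpha)+\kappa(\beta)).\tag{3}$$
The left side is the expected number of such vertices in $N(H_i)$. Each of the following contributes at most $1/10$: bad indices, vertices of $W$, and vertices whose path in (c) ends at a vertex of $W$ with $p\le\alpha$. Every remaining vertex has a path in (c) that contains a vertex of $H_i$ whose interval contains $\alpha$ or $\beta$. The paths are disjoint, so (3) follows.

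Let $u_0$ be the midpoint of $[\ln\theta_0,\ln\theta_1]$, let $\lambda=\ln(10K+1)$, and define
$$A(\rho)=\int_{u_0-\rho}^{u_0+\rho}\kappa(e^u)\,du.$$
A narrow vertex contributes at most $p\ln(q/p)\le q-p$ to this integral. It contributes only if its interval lies in $[e^{u_0-\rho-\lambda},e^{u_0+\rho+\lambda}]$. Thus $A(\rho)\le K$, and (3) gives
$$A(\rho)\le2\big(\kappa(e^{u_0+\rho'})+\kappa(e^{u_0-\rho'})\big)$$
for all $\rho'>\rho+\lambda$ within the range. Integrating over $\rho+\lambda<\rho'<\rho+\lambda+2$ yields $A(\rho+\lambda+2)\ge2A(\rho)$. Since $A(1)\ge1$, the range has length $O(\lambda\log K)$. That is, $\ln(\theta_1/\theta_0)=O(\log^2K)$. ∎

### 4.3 Normalization

**Lemma 4.5.** *Let $(a,b)$ be a linked pair in $J$ with $a\le1\le b$ and level at most $\ell$, given with a chain of height at most $s$. Let $\max(2,s)\le h\le\ell$. There is a procedure, with polynomial time per call, that turns any state $x$ of $J$ with $|x|\le h$ into a state $x^*$ such that:*

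1. *$|x^*|\le|x|$, and some walk from $x$ to $x^*$ has peak at most $|x|+s$ and changes only the interior of $(a,b)$;*
2. *over all calls, the outputs have at most $\ell^{O(h\log h)}$ distinct cop sets.*

*Proof.* The procedure is recursive. A call at depth $i$ receives a linked pair $(a,b)$ of level at most $\ell+i$ with a chain of height at most $s-i$. It changes $x$ only on the interior $I$, and does not increase the level. All auxiliary objects are chosen deterministically from the pair and its chain. Let $j$ be the number of cops of $x$ in $I$. If $j=0$, do nothing.

**Case 1: $4j\le i$.** Take the paths of Lemma 3.2. The *terminals* are the vertices of $N(I)$ and the second vertices of the paths that lie in $I$. The *signature* of $x$ consists of $j$, the terminals that are cops, and the partition of the other terminals by the components of $J[N[I]]$ minus the cops. For this pair, store the first cop set seen with each signature.

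Let $x'$ have the stored cop set on $I$, agree with $x$ on the terminals and outside $I$, and be $0$ on components without terminals. We move from $x$ to $x'$ as $r$ runs through the chain. A vertex on which $x$ and $x'$ differ takes the value $x(v)$, $1$, or $x'(v)$ when $r(v)$ is $0$, $1$, or $2$, respectively. These functions are states.

Their cops in $I$ are cops of $x$ or $x'$, or cops of $r$ at which $\{x(v),x'(v)\}=\{0,2\}$. A path containing a vertex of the last kind also contains a cop of $x$ or $x'$ in $I$, because $x=x'$ at its second vertex. So at most $2j$ paths do. Every other path holds a cop of $r$. Hence there are at most $4j+s-i\le s$ cops in $I$ throughout.

**Case 2: $4j>i$.** Split $(a,b)$ into prime pairs $(c_{t-1},c_t)$ with supports $P_t$, and process them in order. We color vertices so that white vertices have $x\ge1$, black vertices have $x\le1$, red vertices have $x=1$, and no white vertex is adjacent to a black one. To color a vertex *by its value* is to make it white, black, or red when $x$ is $2$, $0$, or $1$. Initially color the vertices with $a\ge1$ by their values.

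Call $t$ *quiet* if all of the following hold:

- no cop of $b$ is born in this pair;
- $P_t$ contains no red vertex;
- the non-red cops of $c_{t-1}$ in $N[P_t]$ all have the same color.

Suppose $t$ is quiet and this color is white, or there are no such cops. For black, work with $2-x$. As $r$ runs through the chain of the pair, replace $x$ on $P_t$ by $\max(x,r)$. This is a state, because a vertex raised to $2$ has only white or red neighbors outside $P_t$.

The level changes by $|r|-|r'|$, where $r'$ is $\min(x,r)$ on $P_t$ and $r$ elsewhere. As $r'$ is a state in $[c_{t-1},c_t]$, the change is at most $s$, and at the end it is at most $0$. Color the newly born vertices white.

If $t$ is not quiet, leave $x$ unchanged. Color the cops of $c_{t-1}$ and the newly born vertices by their values. *Record* the red vertices that are cops of a state of the inner pair.

Finally, recurse on the inner pairs of the non-quiet indices. Every cop of $x$ in $I$ is by then recorded or lies in one of their interiors.

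**Counting.** The interiors at one depth are disjoint. So at depth $i\ge1$ at most $4h/i$ calls are in Case 2, and $O(h\log h)$ calls in total have $j>0$. We describe the output with $O(\log\ell)$ bits per such call and per cop. Cops outside the initial interior are named directly.

In Case 1 the cops in $N(I)$ are already described, and Lemma 4.2 leaves $\ell^{O(j)}$ signatures.

In Case 2, an index that violates one of the first two conditions is determined by the earlier records. Consider an index $t$ that violates only the third. Since $P_t$ is connected and has no red vertex, a path through it from a white to a black vertex contains a cop that is not yet red. So $t$ yields a new record or a call with $j>0$.

To identify $t$, let $t'$ be the previous non-quiet index, or $0$. For $u=t'+1,t'+2,\dots$, merge into one class the non-red cops of $c_{u-1}$ in $N[P_u]$ and the vertices born at $u$. Then $t$ is the first index at which two particular cops of $c_{t'}$, one white and one black, are merged.

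There are $O(\ell)$ non-quiet indices. Hence each such $t$, each record, and each call with $j>0$ takes $O(\log\ell)$ bits. ∎

## 5 Computing pathwidth by Linked Search

We add the vertices of the graph one at a time, as in iterative compression [RSV04]. So we may assume that $G$ comes with a path decomposition of width at most $k+1$ with $O(n)$ bags. Let $h_{\max}=4(k+2)$, and let $\mathcal D$ be given by Lemma 4.3 with $c=h_{\max}$.

### 5.1 The forest

Remove the middle bag and recurse on both halves. Order the vertices by the recursion depth at which they are removed. Build a rooted forest on $V(G)$ by making the first vertex of each component a root, deleting it, and recursing.

For a *node* $t$ of this forest, let $C_t$ be the set of its descendants, including $t$. Then $C_t$ is connected, and $N(C_t)$ consists of ancestors of $t$. The set $W_t=N(C_t)\cup\{t\}$ lies in three bags. The forest has depth $d=O(k\log n)$. Put
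$$K=10\,h_{\max}\,d.$$
A node $t$ *meets*, *contains*, or is *adjacent to* something if $C_t$ does. We write $\operatorname{sn}(t)=\operatorname{sn}(C_t)$.

A *reference* for $t$ is a linkage in $G[N[C_t]]$ with all endpoints in $N(C_t)$. The *trivial* reference makes each vertex of $N(C_t)$ a path and has width $\operatorname{sn}(t)$. The *rank* of $t$ is the least width of a reference, and we fix a *best* reference attaining it. The *entries* of $t$ are the vertices of $C_t$ whose predecessor in the best reference lies in $N(C_t)$. A node is *$s$-heavy* if its rank exceeds $s$. By Lemma 3.4, ranks do not increase down the forest.

A node is *processed* once its rank, $\operatorname{sn}(t)$, and optimal chains for both references are known. An unprocessed node is treated as having infinite rank, infinite $\operatorname{sn}$, and no entries.

### 5.2 The reduction

A *region* is a triple $(Q,L,R)$ with $L,R\subseteq Q\subseteq V(G)$. Its *states* are the states of $G[Q]$ that are at least $1$ on $L$ and at most $1$ on $R$. Let $\partial Q$ be the set of vertices of $Q$ with a neighbor outside $Q$.

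> **Linked Search**
> **Input:** A region with $|\partial Q|\le3h_{\max}$ whose lowest and highest states form a linked pair, and an integer $h$ with $|L|\le h\le h_{\max}$. The unprocessed nodes that meet $Q$ lie on one root-to-leaf path.
> **Question:** Is there a chain of peak at most $h$ from the lowest to the highest state?

**Theorem 5.1.** *Linked Search can be solved in time $2^{O(k\log k\log^2K)}n^{O(1)}$, given answers to the queries "is $\operatorname{sn}(D)\le s$?" for $D\in\mathcal D$ with $N[D]\subseteq Q$, $D\subsetneq Q\setminus(L\cup R)$, and $|N(D)|+s\le h$.*

*Proof of Theorem 1.1.* Such a query is the instance $(N[D],N(D),N(D))$ with bound $|N(D)|+s$, and its interior is smaller. We answer queries recursively and store the answers. Over the whole run there are $O(k|\mathcal D|)$ distinct queries.

To construct a chain for a yes-instance, split it into prime pairs. For each of them try all first and last steps, test the resulting inner pair if it is linked, and recurse on a successful one. After deleting the vertices with $a=2$ or $b=0$, each tested pair is a region. Its boundary $\partial Q$ exceeds that of the original instance by at most $2h$ vertices. There are polynomially many tests.

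We process the nodes bottom-up. For a node $t$, we solve all instances $(N[C_t],L,R)$ with $L,R\subseteq N(C_t)$. Since $\operatorname{sn}(t)\le k+2$, Lemma 3.4 shows that these determine both references. At the roots we obtain optimal chains for the components of $G$.

If $\log n\le k^2$, then $\log K=O(\log k)$. Otherwise $k\log k\log^2K=O(\log n)$. This gives the running time. ∎

## 6 Thin chains

In Sections 6–8 we fix a yes-instance $(Q_0,L_0,R_0)$ with bound $h$. Let $G_0=G[Q_0]$, let $a_0$ and $b_0$ be the lowest and highest states, and let $s_0=h-|L_0|$. All states are states of $G_0$, and $G_0[X]$ means $G[X\cap Q_0]$.

Let $B$ consist of $L_0\cup R_0\cup\partial Q_0$ and, if some unprocessed nodes meet $Q_0$, one vertex of $Q_0$ contained in all of them.

Order all possible steps so that the steps of ancestors precede those of descendants. The *cost* of a step in a chain is the level just before it. Among the chains from $a_0$ to $b_0$ of peak at most $h$, fix one whose vector of costs is lexicographically least.

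Reversing time and replacing $x$ by $2-x$ gives a chain with the same property for another such order. So every statement below has a mirror image.

For $1\le\sigma\le s_0$, a *$\sigma$-gap* is a pair $x<y$ of states of the chain, both of level $h-\sigma$, between which the chain has larger levels. If $\sigma<s_0$, it lies strictly inside a unique $(\sigma+1)$-gap.

**Lemma 6.1.** *Every gap is a prime linked pair.*

*Proof.* Otherwise some $z$ strictly between $x$ and $y$ has minimum level in $[x,y]$. Replace the states $r$ of the gap first by $r\wedge z$ and then by $r\vee z$.

A step of $z$ taken at $r$ becomes cheaper by $|r\vee z|-|z|\ge0$. Any other step becomes cheaper by $|r\wedge z|-|z|\ge0$. By minimality all these amounts are zero. Take a state $r$ between consecutive steps of different kinds. Then $|r\vee z|=|r\wedge z|=|z|$, so $|r|=|z|\le|x|$, a contradiction. ∎

The set $\Phi$ of *marks* of a gap consists of $B$ and the cops of the two states of its inner pair. It includes the cops of $x$ and $y$, and $|\Phi|\le8h_{\max}$. The marks of $(a_0,b_0)$ are $B$. A set or node is *marked* if it contains a mark. An unmarked connected set that meets $Q_0$ lies in $Q_0$, and $x$ and $y$ are constant on it.

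**Lemma 6.2.** *Let $(x,y)$ be an $(s+1)$-gap, or let $(x,y)=(a_0,b_0)$ and $s=s_0$.*

1. *Every $s$-heavy node that meets the interior is marked. At most $K$ nodes are marked.*
2. *Among disjoint unmarked connected subsets of the interior whose neighborhoods lie in a set $X$, at most $|X|$ have $\operatorname{sn}>s$.*

*Proof.* The inner pair, or $(a_0,b_0)$ itself, gives a linkage of width at most $s$ with marked endpoints. If an unmarked node meets the interior, this linkage restricts to a reference for it. Each mark lies in at most $d$ nodes. This proves (1).

In (2), a set that avoids the linkage has $\operatorname{sn}\le s$. Every other set contains the successor of a vertex of $X$. ∎

Fix a node $t$, a reference for it, and a state $x$. Among the vertices of $G_0[N[C_t]]$ with $x\le1$, define the *reachable* ones inductively:

- those in $N(C_t)\cup B$;
- the neighbors of a reachable vertex of value $0$;
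- the successor, in the reference, of a reachable vertex.

Let $\hat x$ be $x$ with all unreachable vertices of $C_t\cap Q_0$ set to $2$. This is a state, and $|\hat x|\le|x|$.

**Lemma 6.3.** *Let $(x,y)$ be a $\sigma$-gap, and let the reference have width at most $\sigma$. Suppose the gap contains a step of a vertex of $N(C_t)$. Then every cop of $x$ in $C_t$ is reachable. So is every vertex of $C_t$ born in the gap before that step.*

*Proof.* Let $U$ be the set on which $x\ne\hat x$, and let $\operatorname{ex}_U$ be the sum of the excess terms that involve $U$. A predecessor of a vertex of $U$ has value $2$ in $\hat x$, so $\operatorname{ex}_U(\hat x)=0$.

Let $r$ run through an optimal chain of the reference, restricted to $Q_0$. The states $(x\vee r)\wedge\hat x$ lead from $x$ to $\hat x$, and their $\operatorname{ex}_U$ is at most $\operatorname{ex}_U(x)+\sigma$. No endpoint of the restricted linkage lies in $U$. By (2), this chain has peak at most $|x|+\sigma=h$.

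Let $z$ have minimum level in $[x,\hat x]$. Taking minima with $z$ gives a chain from $x$ to $z$ of peak at most $h$. Insert it at $x$, and replace each later state $r$ of our fixed chain by $r\vee z$. This lowers the level by $|r\wedge z|-|z|\ge0$. So only steps of vertices in $C_t$ can become more expensive.

The given step precedes all of those in our order. Hence the state $r$ just before it satisfies $|r\wedge z|=|z|\le|x|$. Since $x\le r\wedge z<y$, Lemma 6.1 gives $r\wedge z=x$ and $|z|=|x|$.

It follows that $|\hat x|=|x|$, so $U$ contains no cop. We may therefore take $z=\hat x$, and then $r\wedge\hat x=x$ gives the second claim. ∎

Now fix an $(s+1)$-gap $(x,y)$. For each *stage* $\sigma\in\{s+1,\dots,s_0\}$, let $(x_\sigma,y_\sigma)$ be the $\sigma$-gap containing it. Smaller stages have larger $x_\sigma$. A *$\sigma$-hole* is a component of the subgraph induced by the zeros of $x_\sigma$. For $\sigma>s+1$, it *changes* if $x_{\sigma-1}$ is not zero on all of it.

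**Lemma 6.4.** *A $\sigma$-hole on which $x$ is not identically zero contains a cop of $x$. For any set $C$, the number of stages $\sigma$ at which a $\sigma$-hole inside $C$ changes is at most the number of cops of $x$ in $C$.*

*Proof.* Suppose $x_\sigma\ge1$ on the neighborhood of a set $E$, and $x_\tau\neq x_\sigma$ on $E$ for some $\tau<\sigma$. The function equal to $x_\tau$ on $E$ and to $x_\sigma$ elsewhere is a state strictly between $x_\sigma$ and $y_\sigma$. By Lemma 6.1, $x_\tau$ has more cops in $E$ than $x_\sigma$.

For the first claim, let $E$ be the hole. For the second, let $E_\sigma$ be the union of all $\sigma'$-holes inside $C$ with $\sigma'\ge\sigma$. As $\sigma$ decreases, the number of cops of $x_\sigma$ in $E_\sigma$ never drops, and it grows at each change. ∎

## 7 Locating a gap

Let $M$ be the support of the $(s+1)$-gap $(x,y)$. Let $M^+$ be $M$ together with the neighbors in $G_0$ of the interior. Every vertex of $M^+$ is a mark or lies in the interior. As $M$ is connected, some $w\in M$ satisfies $M\subseteq C_w$.

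The *skeleton* $\mathcal S$ consists of $w$ and those proper descendants $t$ of $w$ that are marked, meet $M^+$, have $\operatorname{sn}(t)>s$, and whose parent is $w$ or $s$-heavy. It is a subtree rooted at $w$.

**Lemma 7.1.** *In time $2^{O(k\log k\log^2K)}n^{O(1)}$ one can list a family containing the skeleton of every gap.*

*Proof.* We give each node $p$ a list $\Lambda(p)$ of $2^{O(\log^2K)}$ nodes. We then show that $\mathcal S$ can be recovered from $w$ by $O(k\log k)$ guesses, each from the list of a node already found. Ancestors of found nodes count as found.

**The lists.** The *ports* of $p$ are the vertices of $B$ and the vertices obtained from $W_p$ by taking at most $h$ successors in the best reference of $p$ or of one ancestor. In particular, the vertices of $W_p$ are ports. There are $K^{O(1)}$ ports. The list $\Lambda(p)$ has three parts.

1. The nodes that contain a port of $p$, and the $s_0$-heavy nodes that meet $Q_0$. There are at most $K$ of the latter by Lemma 6.2.
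2. Certain children of $p$ that meet $Q_0$: those with $\operatorname{sn}>s_0$, and, for each $\sigma\le s_0$ and $e,r\in W_p$, those with $\operatorname{sn}>\sigma$ that are adjacent to both $e$ and $r$. Each of these sets is included only if it has at most $K$ members.
3. Let $r$ be a port and $\sigma\le s_0$. Let $\mathcal T$ consist of all $\sigma$-heavy descendants of $p$, or of those adjacent to a fixed $e\in N(C_p)$. Include $t\in\mathcal T$ if some set $H$ satisfies (a)–(c) of Lemma 4.4 in $G_0[N[C_p]]$, with $W=N(C_p)$ and $Z=C_t$. Here (a) counts the nodes of $\mathcal T$ that meet $N[H]$.

Lemma 4.4 bounds part 3. The existence of $H$ is decided in time $k^{O(k)}n^{O(1)}$ by dynamic programming over the bags $W_t$. One guesses membership in $H$ and $N(H)$, encodes the paths by arcs with degree constraints, and keeps two counters. Superfluous cycles in this encoding are harmless.

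**Segments.** Partition $\mathcal S\setminus\{w\}$ into $O(k)$ vertical paths, called *segments*, on which $C_t\cap\Phi$ is constant. We treat them from the top down. Fix a segment with top $t_1$ and bottom $t^*$, and put $C=C_{t_1}$. The parent of $t_1$ has been found, and all marks in $C$ lie in $C_{t^*}$.

If some vertex of the interior lies outside $C$ and is adjacent to $t^*$, we go directly to Phase 2. Otherwise start at a vertex of $M\cap C_{t^*}$, or at a vertex of the interior adjacent to $t^*$. Follow dependent steps towards $w$ until leaving $C$, which is possible by Lemma 3.3.

We leave along an edge $qe$ with $q\in C$ and $e\in N(C)$. By symmetry, assume that $q$ is born and $e$ dies in the gap. Either $q\in C_{t^*}$, or a path of interior vertices leads from $q$ to a neighbor of $C_{t^*}$. Let $t'$ be the lowest node of the segment containing $q$. Phase 1 finds $t'$, and Phase 2 finds $t^*$.

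**Child steps.** *A node $t$ of the segment that contains $q$, or is adjacent to a vertex of the interior, lies in the list of its parent.*

In the second case, rename that interior vertex $e$ for this argument. We may assume that $t$ avoids $B$. Let $\tau$ be the smallest stage at which some $r\in N(C_t)$ has $x_\tau(r)=0$.

We claim $\operatorname{sn}(t)>\tau-1$. This is clear if $\tau=s+1$. Otherwise $q\in C_t$, and with the trivial reference nothing in $C_t$ is reachable in $x_{\tau-1}$. So $\operatorname{sn}(t)\le\tau-1$ would contradict Lemma 6.3 for the death of $e$.

A sibling that meets $Q_0$ and is adjacent to $r$ and $e$ is marked for the $\tau$-gap or lies in its interior. By Lemma 6.2, at most $K$ such children have $\operatorname{sn}>\tau-1$, so part 2 contains $t$. If $\tau$ does not exist, the same argument gives $\operatorname{sn}(t)>s_0$, and we apply Lemma 6.2 to $(a_0,b_0)$.

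**Jumps.** A *$\tau$-path* is a path in $G_0$ whose vertices, except possibly the last, are zeros of $x_\tau$.

*Let $p$ be above $t$ on the path from $t_1$ to $t'$, with $t$ being $(\tau-1)$-heavy. If a $\tau$-path joins a port of $p$ to $C_t$, then $t\in\Lambda(p)$.*

If the port is in $C_t$, use part 1. Otherwise stop the path at its first vertex in $C_t$. Restart it at its last vertex in $N(C_p)$, if there is one. Let $H$ be the set of zeros of $x_\tau$ in $N[C_p]$, and let $\mathcal T$ consist of the $(\tau-1)$-heavy descendants of $p$ adjacent to $e$.

Since $y_\tau(e)=2$, a node of $\mathcal T$ that meets $N[H]$ is marked for the $\tau$-gap or lies in its interior. So Lemma 6.2 gives (a), and the path gives (b). For (c), apply Lemma 3.2 to $x_\tau\le x$. All cops of $x$ in $C_p$ lie in $C_t$, so each path that starts in $C_p$ reaches $C_t\cup N(C_p)$.

**Phase 1.** To *descend below $\tau$* is to find $t'$, or a node between $t_1$ and $t'$ of rank less than $\tau$. For this it suffices to find the lowest $(\tau-1)$-heavy node of this path and make a child step. We find $t_1$ by a child step, and descend below $s_0+1$ using part 1.

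Call a stage $\tau$ *open* if there is a route consisting of:

- a $\tau$-path from $N(C)$ to a vertex $g$;
- at most $h$ successor moves in the best reference of a node between $t_1$ and $t'$ that contains $g$;
- a $\tau$-path to $C_{t'}$.

If some stage is open, take the smallest one, $\tau$. Let $t''$ be the lowest node between $t_1$ and $t'$ that contains $g$. One jump finds $t''$, or lets us descend below $\tau$. If $t''\neq t'$, the rest of the route passes through $W_{t''}$. Hence a $\tau$-path joins a port of $t''$ to $C_{t'}$, and a second jump lets us descend below $\tau$.

Now let $p\ne t'$ be the lowest node found, and let $\sigma$ be its rank. Then $s<\sigma\le s_0$, and $\sigma$ is not open. By Lemma 6.3, $q$ is reachable in $x_\sigma$ under the best reference of $p$. Take a shortest sequence $v_0,\dots,v_m$ that certifies the reachability of a vertex of $C_{t'}$.

The vertices $v_1,\dots,v_{m-1}$ lie in $C_p\setminus C_{t'}$ and are not marks. So each cop of $x_\sigma$ among them has value $2$ in $x$. Consider a zero $v_i$ with $i<m$ whose $\sigma$-hole lies inside $C$. Either this hole meets or is adjacent to $C_{t'}$, or it is adjacent to such a cop. In the latter case it contains a cop of $x$ by Lemma 6.4, and so meets $C_{t'}$. In both cases a $\sigma$-path through the hole joins $v_i$ to $C_{t'}$.

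If the hole of some zero $v_i$ with $i<m$ left $C$, the last such $i$ would show that $\sigma$ is open, with $g=v_{i+1}$. So all these holes lie inside $C$. The first zero of the sequence, or $v_m$ if there is none, is a port of $p$. If this port lies in $C_{t'}$, part 1 gives $t'$. Otherwise a $\sigma$-path through a hole inside $C$ joins it to $C_{t'}$.

Let $\tau\le\sigma$ be the smallest stage at which this is a $\tau$-path. With a jump and a child step we descend below $\tau$. We call this a *round*, and repeat until $t'$ is found. In a round that does not reach $t'$ we have $\tau>s+1$, so a $\tau$-hole inside $C$ changes. We charge the round to $\tau$.

**Phase 2.** If $t^*$ has not been found, every remaining node of the segment is adjacent to a vertex of the interior. Make a child step to the first of them, $p$. A path from $N(C_p)$ to $C_{t^*}$ has all vertices but the last in the interior.

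Let $H$ be the interior restricted to $N[C_p]$. Then $N[H]\subseteq M^+$ meets at most $K$ nodes that are $s$-heavy, and $N(H)\cap C_p\subseteq C_{t^*}$. So part 3 contains the lowest $s$-heavy node among the remaining ones, if there is one. At most one more child step reaches $t^*$.

**Counting guesses.** Each segment needs $O(1)$ guesses apart from the charged rounds. Consider the segments whose nodes contain at least $2^i$ and fewer than $2^{i+1}$ marks. They lie on at most $|\Phi|/2^i$ vertical paths, whose tops contain fewer than $2^{i+1}$ marks.

A round charged to $\tau$ passes the place where the rank drops below $\tau$. So on one such path the charged stages are distinct. By Lemma 6.4 for its top node, there are fewer than $2^{i+1}$ of them. Summing over $i$ gives $O(k\log k)$ rounds. ∎

## 8 Regions

### 8.1 The region of a gap

We keep the $(s+1)$-gap $(x,y)$. Let $\Sigma$ consist of $w$ and its $s$-heavy descendants that meet $M^+$. By Lemma 6.2, $\Sigma\subseteq\mathcal S$.

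A *cell* is a child of a node of $\Sigma$ that has rank at most $s$. It is *active* if it meets $M^+$, or if it has $\operatorname{sn}\le s$ and is adjacent to $M$. Every active cell is adjacent to a vertex of $M$. Let $Y$ be the union of $\Sigma$, $N(C_w)$, and the sets $C_t$ of the active cells. Then $M^+\subseteq Y$.

A cell uses its trivial reference if $\operatorname{sn}\le s$, and its best reference otherwise. Its *terminals* are its vertices that lie in $B$ or are entries of proper ancestors, together with its own entries if $\operatorname{sn}>s$. A cell with $\operatorname{sn}>s$ has at least one entry. Let $F$ be the set of non-terminal vertices of active cells that lie in $Q_0$.

Among the states that are at most $x$ and agree with $x$ outside $F$, those of minimum level form a lattice by (1). Let $a$ be the least of them. Symmetrically, let $b$ be the greatest minimum-level state that is at least $y$ and agrees with $y$ outside $F$.

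Let $I$ be the interior of $(a,b)$. The *region of the gap* is $(Q,L,R)$, where $Q$ is the support of $(a,b)$ together with $N_{G_0}(I)$, and $L$ and $R$ are the cops of $a$ and $b$ in $Q$. Note that $Q\subseteq Y$. Its states, extended by $x$, are exactly the states in $[a,b]$. Its *scale* is $s$. We also regard the instance as the region of $(a_0,b_0)$, with scale $s_0$.

**Lemma 8.1.** *If an $s$-gap $(x',y')$ lies inside $(x,y)$, then its states $a',b'$ satisfy $a\le a'\le b'\le b$. In particular $Q'\subseteq Q$.*

*Proof.* Let $t'$ be an active cell of $(x',y')$. Let $t$ be its highest ancestor strictly below $w$ of rank at most $s$. Then $t$ is a cell of $(x,y)$. It is active, because either $t=t'$, or $t$ contains the parent of $t'$ and so meets $M^+$. Terminals of $t$ in $C_{t'}$ are terminals of $t'$. Hence $F'\subseteq F$.

Now $a\vee a'$ is a candidate in the definition of $a'$, so $|a\vee a'|\ge|a'|$. Thus $|a\wedge a'|\le|a|$. As $a\wedge a'$ is a candidate for $a$, we get $a\le a'$. The argument for $b$ is symmetric. ∎

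**Lemma 8.2.** *Let $(Q,L,R)$ be the region of a gap or the instance, with scale $s$.*

1. *At most $K$ nodes meeting $Q$ are $s$-heavy. Among the maximal nodes of rank at most $s$ that meet $Q$, only $O(K)$ have $\operatorname{sn}>s$.*
2. *If $|X|\le h$, only $O(k)$ components of $G-X$ inside $Q\setminus(L\cup R)$ have $\operatorname{sn}>s$.*

*Proof.* All nodes counted in (1) are marked or meet the interior of $(x,y)$. Those of the second kind are disjoint, and their neighbors are nodes of the first kind. So Lemma 6.2 gives (1).

For (2), Lemma 6.2 handles the components that are marked or lie in the interior of $(x,y)$. Any other component $D$ lies in $F$, within one cell. If $\operatorname{sn}(D)>s$, it meets a path of the reference of this cell. It contains no entry, so the path enters it from a vertex of $X$ inside the cell. Each vertex of $X$ serves at most one component. ∎

### 8.2 Listing the regions

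**Lemma 8.3.** *In time $2^{O(k\log k\log^2K)}n^{O(1)}$ one can list regions with scales so that the region of every gap is listed.*

*Proof.* Guess $s$ and, by Lemma 7.1, the skeleton $\mathcal S$. They determine $w$, $\Sigma$, and the cells. We show that $K^{O(k)}$ further choices suffice.

Call a vertex *known* if it lies in $\Sigma\cup N(C_w)\cup B$, or is an entry of a node of $\mathcal S$ or of an ancestor of $w$. There are $K^{O(1)}$ known vertices, and none lies in $F$. Let $L^*$ and $R^*$ be the cops of $a$ and $b$ in $Y$, and let $S=L^*\cup R^*$.

**Finding the cops.** We describe how to find $L^*$; the set $R^*$ is symmetric. Guess its known vertices. Let $t$ be an active cell containing a cop of $a$.

Every cop of $a$ in $C_t$ is reachable in $a$. Indeed, the cops of $x$ in $C_t$ are reachable in $x$ by Lemma 6.3, and hence in $a$. So $\hat a\wedge x$ is a candidate for $a$ that has lost exactly the unreachable cops.

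The cell $t$ is marked, since otherwise replacing $a$ by $x$ on $C_t$ would lower the level. So $t\in\mathcal S$ or $\operatorname{sn}(t)\le s$. In both cases all its terminals are known.

Suppose $\operatorname{sn}(t)\le s$ and $t$ has no terminal. Then reachability gives a vertex of $N(C_t)$ with $x=0$, and the choice of $a$ gives one with $x=2$. Every sibling that meets $Q_0$ and is adjacent to both is marked, so there are $O(k)$ of them. Altogether there are $K^{O(1)}$ candidates for $t$, and we guess at most $h$ cells.

Within such a cell, work in $J=G_0[N[C_t]]$. Let $T$ consist of the terminals and the vertices of $J$ in $N(C_t)$. Let $S_0$ be the set of cops of $a$ in $J$ found so far, initially those in $T$.

If a cop is missing, take the first missing cop on a sequence certifying reachability. It may be the successor of a vertex of $S_0$, which we can guess. Otherwise it is adjacent to a component $X$ of the zeros of $a$ in $J$. This component contains a vertex $r$ that lies in $T$ or is the successor of a vertex of $S_0$.

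In $J-S_0$, the set $X$ is important for $r$ and $T\setminus(X\cup S_0)$. Otherwise take a larger set $X'$ as in the definition. Setting $a$ to $0$ on $X'$ and to at most $1$ on $N(X')$ gives a smaller candidate of no larger level.

Let $c$ be the number of neighbors of $X$ in $J-S_0$. We guess $r$ and $c$, then $X\cap T$ by Lemma 4.2 applied to $T\cup\{r\}$, and then $X$ by Lemma 4.1. This finds $c$ new cops with $K^{O(c)}$ choices.

**Finding the interior.** The set $I$ is a union of components of $G_0-S$. Call a component *forced* if it has neighbors in both $L^*\setminus R^*$ and $R^*\setminus L^*$. Call it *free* if it has no known vertex and one of the following holds:

- it lies in a cell that meets $S$;
- it is a whole cell with $\operatorname{sn}\le s$ adjacent to $L^*\triangle R^*$.

The free components are exactly those contained in $F$. They lie in $I$ by the extremality of $a$ and $b$. Consider a component $D$ that is not free.

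Suppose $D$ is unmarked, so that $a,b,x,y$ are all constant on it. If it is forced, then $D\subseteq I$. Conversely, let $D\subseteq I$. It has a vertex outside $F$, so it lies in the interior of $(x,y)$. If it had no neighbor in $R^*\setminus L^*$, raising $x$ to $2$ on $D$ would contradict Lemma 6.1. The same holds for $L^*\setminus R^*$, so $D$ is forced.

Suppose $D$ is marked and has no known vertex. Then $D\not\subseteq I$: otherwise it would contain an unknown entry of a marked active cell with $\operatorname{sn}>s$, but such a cell belongs to $\mathcal S$. If $D$ is forced, it is a whole child of a node of $\Sigma$ and has $\operatorname{sn}>s$. By Lemma 6.2, there are only $O(K)$ forced components of this form.

Thus $I$ consists of the free and the forced components, up to $O(k)$ marked exceptions among $K^{O(1)}$ recognizable candidates. We guess these exceptions. The sets $I$, $L^*$, and $R^*$ determine the region. ∎

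Whenever a candidate list exceeds the bound proved for it, we abandon that guess. So the running times of Lemmas 7.1 and 8.3 also hold on no-instances.

## 9 Algorithm for Linked Search

The algorithm works with the listed regions inside $Q_0$ and with the instance itself.

### 9.1 Automata

Order the vertices $v_1,\dots,v_n$ by their first bag in the given path decomposition, and let $V_j=\{v_1,\dots,v_j\}$. The *frontier* $\partial V_j$ has at most $k+2$ vertices.

For a region $\rho=(Q,L,R)$ of scale $s$, we build a deterministic automaton that reads a state $x$ of $\rho$ with $|x|\le h-s$, one vertex at a time. After $j$ vertices it holds a state of $J_j=G[Q\cap V_j]$ that agrees with $x$ on the frontier. It appends the next value and then performs two operations.

1. Make a one-vertex path of each vertex of $J_j$ that lies in $\partial V_j\cup L\cup R\cup B$ or is an $s$-heavy node. Every other vertex lies in a maximal node of rank at most $s$. Restrict the references of these nodes to the remaining vertices, using the trivial reference when $\operatorname{sn}\le s$. The nodes are pairwise non-adjacent, so running their chains one after another shows that the resulting linkage has width at most $s$. Apply Lemma 4.5 to the pair given by Lemma 3.4.
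2. Let $X$ be the current set of cops. Set to $0$ every component $D\in\mathcal D$ of $G-X$ that lies in $J_j$, avoids $\partial V_j\cup L\cup R$, is a proper subset of $Q_0\setminus(L_0\cup R_0)$, and has $\operatorname{sn}(D)\le s$. These are permitted queries, as $|X|\le h-s$.

Let $\operatorname{nf}_\rho(x)$ be the final state. Neither operation increases the level. Each is realized by a walk that uses at most $s$ additional cops and fixes $\partial V_j\cup L\cup R$. Therefore
$$\text{some walk in }\rho\text{ from }x\text{ to }\operatorname{nf}_\rho(x)\text{ has peak at most }|x|+s.\tag{4}$$

**Lemma 9.1.** *In a yes-instance, the automata of the instance and of the regions of the gaps have $K^{O(k\log k)}$ states per layer.*

*Proof.* A restricted reference path can start only at the successor of one of the one-vertex paths. So Lemma 8.2(1) bounds the number of paths by $K^{O(1)}$, and Lemma 4.5 leaves $K^{O(k\log k)}$ cop sets.

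Fix a cop set $X$. All but $O(k)$ components of $J_j-X$ avoid $\partial V_j\cup L\cup R\cup B$, and these are components of $G-X$. By Lemmas 4.3 and 8.2(2), all but $O(k\log k)$ components have been set to $0$. ∎

We construct each automaton layer by layer and discard the region if it exceeds this bound. If the instance itself is discarded, we answer no.

### 9.2 Tables

We process the regions in order of increasing scale. For a region $\rho$ of scale $s$, we form a weighted graph on the final states of its automaton. Let $x,y$ be states of $\rho$ of level at most $h-s$. We join $\operatorname{nf}_\rho(x)$ to $\operatorname{nf}_\rho(y)$ in two situations.

- **Single move.** The states $x$ and $y$ differ by one move. The weight is $\max(|x|,|y|)+s$.
- **Subregion.** There is a region $\rho'=(Q',L',R')$ of scale $s-1$ with $Q'\subseteq Q$ such that $x$ and $y$ agree outside $Q'$ and restrict to states of $\rho'$. Moreover, every state of $\rho'$, extended by $x$, is a state of $\rho$. If $x$ has $c$ cops outside $Q'$, the weight is
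$$\max\Big(|x|+s,\ \ |y|+s,\ \ c+\delta_{\rho'}\big(\operatorname{nf}_{\rho'}(x|_{Q'}),\operatorname{nf}_{\rho'}(y|_{Q'})\big)\Big).$$

Here $\delta_\rho(\alpha,\beta)$ is the minimum, over paths from $\alpha$ to $\beta$, of the largest weight, and $\delta_\rho(\alpha,\alpha)=|\alpha|$.

To compute the edges, scan $v_1,\dots,v_n$ and choose $x$ and $y$ along the way. It suffices to check the extension condition for the lowest and highest states of $\rho'$. So all conditions concern single vertices, edges, or counts. We keep the values on the frontier, the states of at most four automata, and constantly many counters. This takes time $K^{O(k\log k)}n^{O(1)}$ per pair of regions.

*Proof of Theorem 5.1.* Let $\rho_0$ be the instance. We answer yes exactly when
$$\delta_{\rho_0}\big(\operatorname{nf}_{\rho_0}(a_0),\operatorname{nf}_{\rho_0}(b_0)\big)\le h.$$
The running time follows from Lemmas 8.3 and 9.1.

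*Soundness.* By (4) and induction on the scale, each edge is realized by a walk in its region whose peak is at most its weight. So a positive answer gives a walk from $a_0$ to $b_0$ of peak at most $h$. Lemma 3.1 turns it into a chain.

*Completeness.* Take the chain of Section 6. Let $(x,y)$ be a gap or $(a_0,b_0)$, with region $\rho=(Q,L,R)$ of scale $s$. Let $c$ be the number of cops of $x$ outside $Q$. We show by induction on $s$ that
$$\delta_\rho\big(\operatorname{nf}_\rho(x|_Q),\operatorname{nf}_\rho(y|_Q)\big)\le h-c.$$
The region is listed by Lemma 8.3 and is not discarded by Lemma 9.1. Cut the chain from $x$ to $y$ at all states of level at most $h-s$. Every part is a single step or an $s$-gap, and there are no $0$-gaps.

A single step gives an edge of weight at most $h-c$. The region of an $s$-gap satisfies the subregion conditions, by Lemma 8.1 or because $\rho$ is the instance. By induction its edge also has weight at most $h-c$. These edges form the required path. For $(a_0,b_0)$ we have $c=0$, so the algorithm answers yes. ∎

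## 10 Conclusion

We have shown that optimal path decompositions can be computed in time $2^{O(k\log^3k)}n^{O(1)}$. One logarithm in the exponent comes from counting the rounds in Lemma 7.1, and two come from Lemma 4.4. A polynomial bound in Lemma 4.4 would give $2^{O(k\log^2k)}n^{O(1)}$ with no other change.

We leave open whether $2^{O(k)}n^{O(1)}$ is possible, as our descriptions spend $\Theta(\log k)$ bits on a single cop in several places. We also ask whether an almost single-exponential dependence on $k$ can be combined with linear time or with polynomial space.
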